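\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\title{Anosov representations and extremal growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\g}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\z}{\zeta}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cone}{\mathscr L}
\newcommand{\past}{\mathcal B^-}
\newcommand{\fut}{\mathcal B^+}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ZZ}{\mathscr Z}
\newcommand{\Gp}{\mathcal G}
\DeclareMathOperator{\ii}{i}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}

\newtheorem*{teos}{Theorem}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
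\newtheorem*{teoC}{Theorem C}
\newtheorem*{cors}{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\begin{document}
\maketitle

\begin{abstract}
Let $\rho$ be an Anosov representation of a hyperbolic group into a real semi-simple algebraic group. We determine Quint's growth indicator on the boundary of Benoist's limit cone: all the growth along a face is produced by subgroups whose entire limit cone lies in that face. It follows that the growth indicator vanishes on the boundary for every Zariski dense Anosov subgroup of $\SL(3,\R)$ and for generic Hitchin representations. We also construct Zariski dense Hitchin representations for which it does not. The proof rests on a rigidity theorem for arbitrary ergodic measures of positive entropy.
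\end{abstract}

\tableofcontents

\section{Introduction}

In a symmetric space of higher rank, the exponential growth of a discrete group depends on a direction. Benoist \cite{limite} described the cone of directions that occur, and Quint \cite{quint2} introduced the function that measures the growth in each of them. This article is concerned with the extremal directions. We begin with the definitions.

Let $G$ be a connected real semi-simple algebraic group, $\mathfrak a$ a Cartan subspace, $\Pi$ a set of simple roots and $\ii$ the opposition involution. Fix a non-empty $\ii$-invariant subset $\theta\subset\Pi$, with flag variety $\mathscr F_\theta$, and put $\mathfrak a_\theta=\bigcap_{\alpha\notin\theta}\ker\alpha$. The reader may keep in mind the case $\theta=\Pi$.

\begin{defi}
Let $\G$ be a non-elementary hyperbolic group with word length $|\cdot|$. A representation $\rho:\G\to G$ is \emph{$\theta$-Anosov} if there are $c,C>0$ such that every $\alpha\in\theta$ is at least $c|\g|-C$ on the Cartan projection of $\rho(\g)$, for all $\g\in\G$.
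\end{defi}

The notion is due to Labourie \cite{labourie} and Guichard-Wienhard \cite{GW}; for this form of it see \cite{KLP,BPS}. Such a representation has an equivariant limit map $\z:\partial\G\to\mathscr F_\theta$.

Denote by $a(\g)$ and $\lambda(\g)$ the Cartan and Jordan projections of $\rho(\g)$, projected orthogonally to $\mathfrak a_\theta$. The \emph{limit cone} $\cone_\D$ of a subgroup $\D$ of $\G$ is the smallest closed convex cone containing $\lambda(\D)$. The \emph{growth indicator} of $\D$ is
$$\psi_\D(v)=\|v\|\inf_{\mathscr C}\limsup_{s\to\infty}\frac{\log\#\{\g\in\D:a(\g)\in\mathscr C,\ \|a(\g)\|\leq s\}}s,$$
where $\mathscr C$ runs over the open cones containing $v\neq0$, and $\psi_\D(0)=0$.

\begin{teo}[Benoist \cite{limite}, Quint \cite{quint2}; Kim-Oh-Wang \cite{KOW} for $\theta\neq\Pi$]\label{teo:BQ}
If $\rho(\D)$ is Zariski dense then $\cone_\D$ has non-empty interior. The function $\psi_\D$ is concave, non-negative on $\cone_\D$, positive on its interior and $-\infty$ outside $\cone_\D$.
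\end{teo}

Sambarino \cite{hyper}, after Quint's work on Schottky groups \cite{quints}, studied $\psi_\G$ for Zariski dense hyperconvex representations. These are the Zariski dense $\Pi$-Anosov representations of fundamental groups of closed negatively curved manifolds.

\begin{teos}[Sambarino \cite{hyper}]
For such a representation, $\psi_\G$ is analytic and strictly concave in the interior of $\cone_\G$, and its tangent becomes vertical at the boundary.
\end{teos}

His proof attaches an equilibrium state to each linear form tangent to $\psi_\G$, and reads the value of $\psi_\G$ as its entropy. No linear form is tangent at a boundary direction, so neither this method nor Patterson-Sullivan theory gives the values of $\psi_\G$ on $\partial\cone_\G$.

Canary-Kim \cite{CK} recently took up the problem of these boundary values, for products of two convex co-compact actions on real hyperbolic spaces. They prove that $\psi_\G$ vanishes on the boundary for a pair of distinct hyperbolic structures on a closed surface, and they give pairs of free and of quasi-Fuchsian groups for which it does not. Their vanishing theorem relies on the maximally stretched laminations of Thurston \cite{thurston} and Gu\'eritaud-Kassel \cite{GK}, which are not available for general Anosov representations.

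Our main result applies to every Anosov representation. By a \emph{face} of $\cone_\G$ we mean a convex subcone that contains $u,u'\in\cone_\G$ whenever it contains $u+u'$.

\begin{teoA}[Theorem \ref{teo:A} and Corollary \ref{cor:faces}]
Let $\rho:\G\to G$ be $\theta$-Anosov.
\begin{itemize}
\item[i)] The function $\psi_\G$ takes a positive value on a face of $\cone_\G$ if and only if this face contains the limit cone of a non-elementary subgroup of $\G$.
\item[ii)] If $v$ spans an extreme ray of $\cone_\G$ and $\psi_\G(v)>0$, then there is a subgroup $\D$ with $\cone_\D=\R_+v$ and $\psi_\D(v)=\psi_\G(v)$.
\item[iii)] If $\rho$ is Zariski dense, $v\in\partial\cone_\G$ and $\psi_\G(v)>0$, then
$$\psi_\G(v)=\max\big\{\psi_{\D_1}(v_1)+\cdots+\psi_{\D_k}(v_k)\big\}.$$
The maximum is over the subgroups $\D_j$ whose limit cones lie in the smallest face containing $v$, and the vectors $v_j\in\cone_{\D_j}$ with $v-\sum v_j\in\cone_\G$.
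\end{itemize}
\end{teoA}

Thus, if exponentially many elements are \emph{almost} extremal, then a whole non-abelian free group is \emph{exactly} extremal. By Theorem \ref{teo:BQ} such a group is not Zariski dense. This makes the criterion easy to apply.

\begin{cors}[Corollary \ref{cor:vanish}]
Let $\rho:\G\to G$ be Zariski dense and $\theta$-Anosov.
\begin{itemize}
\item[i)] The function $\psi_\G$ vanishes on every extreme ray of $\cone_\G$ outside a finite set of rays that depends only on $G$ and $\theta$.
\item[ii)] If $G=\SL(3,\R)$ or $\SL(3,\mathbb C)$, or more generally if $\theta=\{\alpha,\ii\alpha\}$ with $\alpha\neq\ii\alpha$, then $\psi_\G=0$ on $\partial\cone_\G$.
\item[iii)] If every non-elementary subgroup has Zariski dense image, then $\psi_\G=0$ on $\partial\cone_\G$.
\end{itemize}
\end{cors}

By Long-Reid-Wolff \cite{LRW}, the last hypothesis holds for all Hitchin representations in $\PSL(d,\R)$ outside a countable union of proper subvarieties. For the remaining ones there is an explicit formula. Put $u=\frac12(d-1,d-3,\ldots,1-d)$. Call a non-elementary subgroup \emph{Fuchsian} if the Zariski closure of its image has a principal $\mathfrak{sl}(2,\R)$ as Lie algebra. Let $\delta(\rho)$ be the supremum of the critical exponents of the Fuchsian subgroups in the hyperbolic plane, with $\delta(\rho)=0$ if there are none.

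\begin{teoB}[Propositions \ref{prop:hitchin} and \ref{prop:example}]
Let $\rho$ be a Zariski dense Hitchin representation in $\PSL(d,\R)$, with $d\geq3$ and $d\neq7$. Then for every $v\in\partial\cone_\G$
$$\psi_\G(v)=\delta(\rho)\max\{t\geq0:v-tu\in\cone_\G\}.$$
For every $d\geq6$ and every genus at least two, there is a Zariski dense Hitchin representation with $u\in\partial\cone_\G$ and $\psi_\G(u)>0$.
\end{teoB}

When $d=7$, subgroups of $\mathrm G_2$ must also be allowed in Theorem A. We do not decide whether a positive boundary value occurs for $d=4$ or $5$.

The vanishing theorem of Canary-Kim extends as follows.

\begin{cors}[Corollary \ref{cor:stretch}]
Let each of $\ell,\ell':\G\to\R$ be either a simple root length of a Hitchin representation in some $\PSL(d,\R)$, or the translation length of a convex co-compact action on a real hyperbolic space. If $L=\sup\ell'/\ell$ is different from $1$, then
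$$\lim_{\eps\to0}\limsup_{s\to\infty}\frac{\log\#\{[\g]\in[\G]:\ell(\g)\leq s,\ \ell'(\g)\geq(L-\eps)\ell(\g)\}}s=0.$$
\end{cors}

Here $[\G]$ is the set of conjugacy classes of infinite order. For two Hitchin representations one has $L>1$ unless $\ell=\ell'$, since both lengths have entropy one (Potrie-Sambarino \cite{PS}; see \cite{CDPW}).

We now explain the proof of Theorem A. The geodesics of $\G$ are coded by a subshift, and an invariant probability $\mu$ on it has an entropy and a Lyapunov vector $\lambda(\mu)\in\cone_\G$. By a variational principle, growth in an extremal direction yields an ergodic measure of positive entropy with extremal Lyapunov vector. Nothing else is known about this measure, so we need a statement that holds for all of them.

\begin{teoC}[Theorems \ref{teo:rigid} and \ref{teo:interior}]
Let $\rho$ be $\theta$-Anosov. Every ergodic measure $\mu$ of positive entropy is carried by a non-elementary subgroup $\D$, with limit set $\Lambda_\D\subset\partial\G$, such that:
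\begin{itemize}
\item[i)] on a set of positive measure, the stable and unstable conditional measures of $\mu$ live on $\Lambda_\D$, and give zero mass to every proper subvariety of the Zariski closure of $\z(\Lambda_\D)$;
\item[ii)] the vector $\lambda(\mu)$ lies in the relative interior of $\cone_\D$.
\end{itemize}
\end{teoC}

For independent random products, statements of these two kinds are due to Furstenberg \cite{furstenberg} and to Breuillard-Sert \cite{BS}. Theorem C assumes no independence and no Gibbs property.

The only substitute for independence is that, in any stationary process, the past holds $o(n)$ information about the next $n$ letters. (Compare the asymptotic product structure of Barreira-Pesin-Schmeling \cite{BaPS}.) We deduce that the linear span of a conditional measure is a random subspace whose law has dimension zero. If this law had no atom, then zooming in on it would produce an invariant measure on the projectivized tangent bundle of a Grassmannian, and the Anosov condition forbids this. The stabilizer of an atom is the group $\D$. The passage from almost invariant measures near the diagonal to an invariant measure on directions is borrowed from the theory of relative property (T); see Burger \cite{burger} and Ioana-Shalom \cite{IS}.

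To obtain ii) we use that exchanging the ends of two extremal geodesics cannot improve them. Bochi-Rams \cite{BR} used this idea to prove that the optimizing measures of certain dominated $2\times2$ cocycles have zero entropy. Gao-Shen \cite{GS} proved a zero entropy theorem for analytic potentials over analytic expanding maps of the circle. Both results concern dynamics in dimension one. Statement i) is what allows us to work in a flag variety of any dimension.

\section{Anosov representations and random geodesics}

Fix a finite symmetric generating set $\mathcal A$ of $\G$. The letters $c$ and $C$ denote positive constants whose values may change.

\subsubsection*{Linear representations}

Let $V$ be a Euclidean space and let $s_1\geq s_2\geq\cdots$ denote singular values. A line is often represented by a unit vector. A representation $\tau:\G\to\GL(V)$ is \emph{projective Anosov} if $(s_2/s_1)(\tau\g)\leq Ce^{-c|\g|}$. There are then continuous equivariant maps $\xi:\partial\G\to\P(V)$ and $\eta:\partial\G\to\P(V^*)$ with the following properties \cite{BPS,GGKW}.
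\begin{itemize}
\item[(P1)] The form $\eta(y)$ vanishes on $\xi(x)$ if and only if $x=y$.
\item[(P2)] If $\g_n\to x$ and $\g_n^{-1}\to y$, then $\tau(\g_n)/\|\tau(\g_n)\|\to\xi(x)\otimes\eta(y)$ up to sign.
\item[(P3)] If two geodesic rays from the identity share their first $n$ edges and end at $x$ and $x'$, then $d(\xi(x),\xi(x'))\leq Ce^{-cn}$.
\end{itemize}
Duals and tensor products of projective Anosov representations are projective Anosov, with the obvious limit maps.

Let $\rho:\G\to G$ be $\theta$-Anosov. By Tits \cite{tits}, for each $\alpha\in\theta$ there is a proximal representation $V_\alpha$ of $G$ whose highest weight is a multiple of the fundamental weight of $\alpha$. Its composition $\tau_\alpha$ with $\rho$ is projective Anosov, with limit maps $\xi_\alpha,\eta_\alpha$. The highest weights identify $\mathfrak a_\theta$ with $\R^\theta$. For suitable norms, the coordinates of $a(\g)$ and of $\lambda(\g)$ are then the logarithms of the norms and of the spectral radii of the $\tau_\alpha(\g)$. The norm $\|a(\g)\|$ lies between $c|\g|-C$ and $C|\g|$. Property (P2) gives
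\begin{equation}\label{eq:jordan}
\lambda(\g_n)=a(\g_n)+O(1)\quad\text{if }\g_n\to x,\ \g_n^{-1}\to y\text{ and }x\neq y.
\end{equation}
We regard $\mathscr F_\theta$ as a subvariety of $M=\prod_{\alpha\in\theta}\P(V_\alpha)\times\P(V_\alpha^*)$, so that $\z=(\xi_\alpha,\eta_\alpha)_{\alpha}$.

\subsubsection*{Coding}

Order $\mathcal A$. The \emph{normal form} of $\g$ is the lexicographically first of the shortest words that represent it. Subwords of normal forms are normal forms, and the normal forms are recognized by a finite automaton \cite{epstein}. Let $\Sigma\subset\mathcal A^{\mathbb Z}$ be the set of sequences all of whose finite subwords are normal forms, and let $\sigma$ be the shift. A long path in the automaton contains a loop near each end. Hence there is $N$ such that every long normal form, with its first and last $N$ letters removed, occurs in a point of $\Sigma$.

For $\om\in\Sigma$ and $n\geq0$ put
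$$\g_n(\om)=\om_0\cdots\om_{n-1},\qquad\g_{-n}(\om)=\om_{-1}^{-1}\cdots\om_{-n}^{-1}.$$
This is a geodesic through the identity. Its endpoints $\om^\pm=\lim\g_{\pm n}(\om)$ are distinct and continuous in $\om$. For $n\in\mathbb Z$ one has $\g_n(\om)^{-1}=\g_{-n}(\sigma^n\om)$ and $(\sigma^n\om)^\pm=\g_n(\om)^{-1}\om^\pm$.

If $\tau$ is projective Anosov then, for all $\om\in\Sigma$ and $n\geq0$,
\begin{equation}\label{eq:expand}
\big\|\tau(\g_{\pm n}(\om))\,\xi((\sigma^{\pm n}\om)^\pm)\big\|\geq c\,\|\tau(\g_{\pm n}(\om))\|.
\end{equation}
Indeed, consider a sequence of pairs $(\om,n)$ with $n\to\infty$ and $\sigma^n\om\to\om'$. Then $\g_n(\om)^{-1}\to\om'^-$ and $(\sigma^n\om)^+\to\om'^+$, so the inequality follows from (P1), (P2) and compactness. The other sign is symmetric.

Define the continuous map $F:\Sigma\to\R^\theta$ by $F(\om)=(\log\|\tau_\alpha(\om_0)\xi_\alpha((\sigma\om)^+)\|)_\alpha$. Its Birkhoff sums are
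\begin{equation}\label{eq:birkhoff}
F_n(\om)=\big(\log\|\tau_\alpha(\g_n(\om))\xi_\alpha((\sigma^n\om)^+)\|\big)_\alpha=a(\g_n(\om))+O(1).
\end{equation}
For an invariant probability $\mu$ on $\Sigma$, let $h(\mu)$ be its entropy and $\lambda(\mu)=\int Fd\mu$ its \emph{Lyapunov vector}.

\subsubsection*{Growth and entropy}

The next two lemmas are the two halves of a standard variational principle.

\begin{lema}\label{lema:upper}
If $\psi_\G(v)>0$, there are an invariant probability $\mu$ and $t>0$ such that $v=t\lambda(\mu)$ and $\psi_\G(v)\leq t\,h(\mu)$.
\end{lema}

\begin{proof}
Assume $\|v\|=1$. There are $s_k\to\infty$ and sets $E_k\subset\G$, each made of elements of the same length $n_k$, such that $\|a\|\leq s_k$ on $E_k$, the directions of $a(E_k)$ tend to $v$, and $\log\#E_k\geq(\psi_\G(v)-o(1))s_k$. Remove $N$ letters from both ends of the normal forms of $E_k$, and for each resulting word choose a point of $\Sigma$ that starts with it. Let $\mu$ be a limit of the uniform measures on the orbit segments of length $n_k-2N$ of these points. Along the corresponding subsequence, Misiurewicz's argument \cite[proof of Theorem 8.6]{walters} gives $h(\mu)\geq\limsup\frac1{n_k}\log\#E_k$. By \eqref{eq:birkhoff}, $\lambda(\mu)=v/t$ with $0<1/t\leq\liminf s_k/n_k$.
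\end{proof}

\begin{defi}
A subgroup $\D$ \emph{carries} an ergodic measure $\mu$ if there is a set $A\subset\Sigma$ of positive measure such that $\g_n(\om)\in\D$ whenever $\om$ and $\sigma^n\om$ both belong to $A$.
\end{defi}

\begin{lema}\label{lema:lower}
If $\D$ carries $\mu$, then $\lambda(\mu)\in\cone_\D$ and $\psi_\D(\lambda(\mu))\geq h(\mu)$.
\end{lema}

\begin{proof}
Almost every $\om\in A$ is a limit of points $\sigma^n\om\in A$ with $n\to\infty$. Along these times, \eqref{eq:jordan} and \eqref{eq:birkhoff} give $\lambda(\g_n(\om))/n\to\lambda(\mu)$. Next, $\mu(A\cap\sigma^{-n}A)\geq\mu(A)^2/2$ for infinitely many $n$. For these $n$, the theorems of Birkhoff and of Shannon-McMillan-Breiman provide $e^{nh(\mu)-o(n)}$ normal forms of elements $\g\in\D$ with $a(\g)=n\lambda(\mu)+o(n)$.
\end{proof}

\section{Measures of positive entropy are rigid}

In this section $\mu$ is ergodic with entropy $h>0$, and $\tau:\G\to\GL(V)$ is any projective Anosov representation. We ignore sets of measure zero.

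The \emph{past} $\past$ is the $\sigma$-algebra generated by $(\om_n)_{n<0}$ and the \emph{future} $\fut$ is generated by $(\om_n)_{n\geq0}$. We shall only use that the words of $\Sigma$ are geodesic and represent distinct elements of $\G$. These properties survive the time reversal $\om_n\mapsto\om_{-1-n}^{-1}$, so every statement has a version with past and future exchanged.

Write $H$ for Shannon entropy, $I$ for mutual information, and $W_n=(\om_0,\ldots,\om_{n-1})$. Since $H(W_n|\past)=nh$, one has
\begin{equation}\label{eq:info}
I(W_n;\past)=H(W_n)-nh=o(n).
\end{equation}

\begin{lema}\label{lema:atoms}
The conditional law of $\om^+$ given the past has no atoms.
\end{lema}

\begin{proof}
By Birkhoff's theorem, the conditional probability of $W_n(\om)$ given the past is $e^{-nh+o(n)}$. So the conditional law of the future has no atoms. Geodesic rays from the identity with the same endpoint stay uniformly close, and $\g_n(\om)$ determines $W_n(\om)$. Hence only finitely many futures have a given endpoint.
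\end{proof}

\subsubsection*{Thin subspaces}

Embed the Grassmannian $\Gr_k(V)$ in a Euclidean space, and let $\Q_n$ be the partition into dyadic cubes of side $2^{-n}$.

\begin{defi}
A measurable map $Z:\Sigma\to\Gr_k(V)$ is \emph{equivariant} if $Z(\sigma\om)=\om_0^{-1}Z(\om)$. It is \emph{thin} if $H(\Q_n(Z))=o(n)$.
\end{defi}

\begin{lema}\label{lema:both}
A thin equivariant map is both $\past$-measurable and $\fut$-measurable.
\end{lema}

\begin{proof}
Choose an integer $l\geq1$ such that the generators are $2^l$-Lipschitz on $\Gr_k(V)$. Let $\mathcal P$ be a finite partition of $\Gr_k(V)$ whose boundary is negligible for the law of $Z$, and put $Q=\Q_{2ln}(Z)$. For $j<n$, the pair $(Q,W_j)$ determines $Z\circ\sigma^j$ up to $O(2^{-ln})$. Hence $H(\mathcal P(Z\circ\sigma^j)|Q,W_j)=o(1)$ as $n\to\infty$, uniformly in $j$. For any fixed $p$ it follows that
$$nh\leq H(Q)+\sum_{j<n}H(\om_j|Q,W_j)\leq nH(\om_0|\mathcal P(Z),\om_{-p},\ldots,\om_{-1})+o(n).$$
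Refining $\mathcal P$ and letting $p\to\infty$ gives $H(\om_0|Z,\past)=h$. By equivariance and the chain rule, $H(W_n|Z,\past)=nh=H(W_n|\past)$.

Thus, given the past, $Z$ is independent of the future. Given the past it is also a function of the future, so it is constant. The other assertion follows by reversing time.
\end{proof}

\subsubsection*{The span of a conditional measure}

\begin{prop}\label{prop:span}
There are $k$ and a thin equivariant map $S:\Sigma\to\Gr_k(V)$ such that almost surely:
\begin{itemize}
\item[i)] $S(\om)$ contains $\xi(\om^+)$ and $\xi(\om^-)$;
\item[ii)] the conditional law of $\xi(\om^+)$ given the past, and that of $\xi(\om^-)$ given the future, give zero mass to every subspace that does not contain $S(\om)$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Construction.} Consider the random subspaces $E(\om)\supset\xi(\om^+)$ that agree with a $\past$-measurable map on each piece of some countable measurable partition of $\Sigma$. This class is stable under finite intersections. It is also stable under countable ones, because a decreasing sequence of subspaces is stationary. Minimizing $\int\dim E\,d\mu$, we find a smallest element $S^+$.

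The map $\om\mapsto\om_0S^+(\sigma\om)$ is in the class and has the same mean dimension, so it equals $S^+$. Thus $S^+$ is equivariant, and it has constant dimension $k$ by ergodicity. Moreover, almost surely,
\begin{equation}\label{eq:diffuse}
\mu\big(\xi(\om^+)\subset E,\ S^+\not\subset E\ \big|\ \past\big)=0\quad\text{for every subspace }E.
\end{equation}
Otherwise measurable selection would give a $\past$-measurable $E$ that violates \eqref{eq:diffuse} with positive probability. The map equal to $E$ where $\xi(\om^+)\subset E$, and to $V$ elsewhere, would be in the class and would not contain $S^+$.

\emph{Thinness.} Let $A$ be a piece of positive measure on which $S^+$ is a function of the past, and let $\mu_A$ be the normalized restriction of $\mu$. Since $\Q_m$ has $e^{O(m)}$ atoms on the Grassmannian and finitely many pieces almost fill $\Sigma$, it suffices to prove that $S^+$ is thin for $\mu_A$. By \eqref{eq:info},
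$$\mu(A)\,I_{\mu_A}(W_n;\past)\leq I(W_n;\past)+\log2=o(n).$$
Sample a past according to $\mu_A$, and then $k$ conditionally independent futures. Let $x_1,\ldots,x_k$ be their endpoints and let $\mathbf W_n$ be the $k$-tuple of their initial words of length $n$. Conditional independence gives
$$I(\mathbf W_n;\past)\leq k\,I_{\mu_A}(W_n;\past)=o(n).$$
By \eqref{eq:diffuse}, the lines $\xi(x_j)$ almost surely span $S^+$. So $\|\xi(x_1)\wedge\cdots\wedge\xi(x_k)\|\geq1/n$ with probability $1-o(1)$. By (P3), on this event $\mathbf W_n$ determines $S^+$ up to $Cne^{-cn}$. Take $m=\lfloor\eps n\rfloor$ with $\eps>0$ small and fixed. Then $H(\Q_m(S^+)|\mathbf W_n)=o(n)$, and
$$H(\Q_m(S^+))\leq I(\mathbf W_n;\past)+H(\Q_m(S^+)|\mathbf W_n)=o(m).$$
By Lemma \ref{lema:both}, $S^+$ is measurable for both $\past$ and $\fut$.

\emph{Symmetry.} Reversing time gives a map $S^-\supset\xi(\om^-)$ with the same properties. It remains to prove that $S^+=S^-$.

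By Lemma \ref{lema:atoms}, $S^+(\om)$ contains $\xi(x)$ for some $x\neq\om^+$. By recurrence, $(\sigma^{-n}\om,S^+(\sigma^{-n}\om))$ tends to $(\om,S^+(\om))$ along a sequence $n\to\infty$. Choose vectors $v_n\in S^+(\sigma^{-n}\om)$ tending to $\xi(x)$. Along this sequence $\g_{-n}(\om)\to\om^-$ and $\g_{-n}(\om)^{-1}\to\om^+$. By (P1) and (P2), the directions of the vectors $\tau(\g_{-n}(\om))v_n\in S^+(\om)$ tend to $\xi(\om^-)$.

Hence $S^+$ contains $\xi(\om^-)$. Since it is $\fut$-measurable, the minimality of $S^-$ gives $S^-\subset S^+$. The other inclusion is symmetric.
\end{proof}

The next proposition is the central step.

\begin{prop}\label{prop:atomic}
The map $S$ takes only countably many values.
\end{prop}

\begin{proof}
Let $m$ be the law of $S$ on $Y=\Gr_k(V)$. If $m$ has an atom then, by ergodicity, $S$ takes its values in the $\G$-orbit of that atom. Assume that $m$ has no atom. For a measure $\nu$, write $\nu_B$ for its normalized restriction to a set $B$.

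\emph{Step 1: small balls are almost equivariant.} Let $K\geq2$ be a Lipschitz constant for the generators on $Y$. The sequence
$$-\int\log m(B(s,K^{-2n}))\,dm(s)$$
is non-decreasing, and it is $o(n)$ because $S$ is thin. Its increments therefore tend to zero along a subsequence. This gives a sequence $r\to0$ along which
\begin{equation}\label{eq:annulus}
m(B(s,r/K^2))/m(B(s,r))\to1\quad\text{in $m$-probability.}
\end{equation}
For $g\in\mathcal A$, let $m^g$ be the image under $S$ of the restriction of $\mu$ to $\{\om_0=g\}$. Then $m^g\leq m$ and, by equivariance, $m^g\leq g_*m$. Put $B=B(s,r/K)$, so that
$$gB(g^{-1}s,r/K^2)\subset B\subset gB(g^{-1}s,r).$$
Consider the five probability measures
$$m_{B(s,r)},\qquad m_B,\qquad(m^g)_B,\qquad(g_*m)_B,\qquad g_*\big(m_{B(g^{-1}s,r)}\big).$$
The total variation distance between two consecutive ones tends to zero in $m^g$-measure. For the first and the last pair this follows from \eqref{eq:annulus}. For the other two it is the Lebesgue-Besicovitch differentiation theorem, applied to the densities $dm^g/dm$ and $dm^g/dg_*m$, which are positive $m^g$-almost everywhere. Consequently
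\begin{equation}\label{eq:almost}
\int\big\|(\om_0^{-1})_*m_{B(S(\om),r)}-m_{B(S(\sigma\om),r)}\big\|\,d\mu(\om)\to0.
\end{equation}

\emph{Step 2: an invariant measure on directions.} Let $\kappa^r_s$ be the image of $m_{B(s,r)}$ under the map $s'\mapsto\R\exp_s^{-1}(s')\in\P(T_sY)$. It is well defined because $m$ has no atom. Passing to a subsequence, $\int\kappa^r_s\,dm(s)$ converges to a measure $\int\kappa_s\,dm(s)$ on the compact bundle $\P(TY)$. For each continuous function $f$ on this bundle, $\kappa_s^r(f)\to\kappa_s(f)$ weakly in $L^2(m)$. Hence the measures $\int\delta_\om\otimes\kappa^r_{S(\om)}\,d\mu$ converge to
$$P=\int\delta_\om\otimes\kappa_{S(\om)}\,d\mu(\om).$$
The direction from $gs$ to $gs'$ differs by $O(d(s,s'))$ from the image under $dg$ of the direction from $s$ to $s'$. Together with \eqref{eq:almost}, this shows that $P$ is invariant under the homeomorphism $\Phi(\om,t)=(\sigma\om,\om_0^{-1}t)$ of $\Sigma\times\P(TY)$.

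\emph{Step 3: contradiction.} A direction at $s$ is represented by a non-zero map $T\in\Hom(s,V/s)$. Under $P$, this direction is independent of $\om$ given $S$. Given $S$, the laws of $\xi(\om^+)$ and $\xi(\om^-)$ do not charge proper subspaces of $S$, by Proposition \ref{prop:span} and Lemma \ref{lema:both}. Thus the function
$$D(\om,T)=\frac{\|T\xi(\om^+)\|}{\|T\xi(\om^-)\|}$$
is finite and positive $P$-almost everywhere.

Let $g\in\GL(V)$, and let $v\in s$ be a unit vector with $\|gv\|\geq c\|g\|$. The induced map $\bar g:V/s\to V/gs$ satisfies $\|\bar g\|\,\|gv\|\leq\|\wedge^2g\|=s_1(g)s_2(g)$. For $T'=\bar gTg^{-1}$ and $v'=gv/\|gv\|$ this gives
$$\|T'v'\|\leq c^{-2}(s_2/s_1)(g)\,\|Tv\|.$$
Let $T_n$ be the image of $T$ under $\g_n(\om)^{-1}$. By \eqref{eq:expand}, the last inequality applies to $g=\tau(\g_n(\om))^{-1}$ with $v=\xi(\om^-)\in S(\om)$. It also applies to $g=\tau(\g_n(\om))$ with $v=\xi((\sigma^n\om)^+)\in S(\sigma^n\om)$. We obtain
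$$\|T_n\xi((\sigma^n\om)^-)\|\leq Ce^{-cn}\|T\xi(\om^-)\|,\qquad\|T\xi(\om^+)\|\leq Ce^{-cn}\|T_n\xi((\sigma^n\om)^+)\|.$$
So $D\circ\Phi^n\to\infty$ almost everywhere, which contradicts Poincar\'e's recurrence theorem.
\end{proof}

\subsubsection*{The carrying subgroup}

We return to the $\theta$-Anosov representation $\rho$. Let $\ZZ$ be a subvariety of $M$. We say that a measure $\nu$ on $\partial\G$ is \emph{diffuse in $\ZZ$} if $\z_*\nu$ is concentrated on $\ZZ$ and gives zero mass to every proper subvariety of $\ZZ$. This property passes to averages and to absolutely continuous measures.

\begin{teo}\label{teo:rigid}
The measure $\mu$ is carried by a non-elementary subgroup $\D$, by means of a set $A$ that is measurable for both $\past$ and $\fut$, with the following property. On $A$, the conditional laws of $\om^+$ given the past and of $\om^-$ given the future are concentrated on $\Lambda_\D$, and are diffuse in the Zariski closure $\ZZ$ of $\z(\Lambda_\D)$.
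\end{teo}

\begin{proof}
Embed $M$ in $\P(V)$, where $V=\bigotimes_\alpha V_\alpha\otimes V_\alpha^*$. Each $V^{\otimes j}$ is a projective Anosov representation with limit map $\z^{\otimes j}$. Let $S_j$ be the subspace given by Proposition \ref{prop:span}, and put
$$Z(\om)=\{z\in M:z^{\otimes j}\subset S_j(\om)\text{ for all }j\geq1\}.$$
This subvariety is equivariant and contains $\z(\om^\pm)$. By the Noetherian property, for each $\om$ it is defined by finitely many of these conditions. By Proposition \ref{prop:atomic} it takes only countably many values. Choose a value $\ZZ$ such that $A=\{Z=\ZZ\}$ has positive measure, and let $\D$ be its stabilizer in $\G$. Then $\D$ carries $\mu$, and $A$ is measurable for both $\sigma$-algebras by Lemma \ref{lema:both}.

A homogeneous polynomial of degree $j$ on $V$ is a linear form on $V^{\otimes j}$. If its zero set has positive conditional measure, then this form vanishes on $S_j(\om)$, so the polynomial vanishes on $Z(\om)$. Thus on $A$ the conditional laws are diffuse in $\ZZ$.

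Almost every $\om\in A$ returns to $A$ infinitely often in both directions, so $\om^\pm\in\Lambda_\D$. By Lemma \ref{lema:atoms} the set $\Lambda_\D$ is infinite. Hence $\D$ is non-elementary and acts minimally on $\Lambda_\D$. The closed invariant set $\z^{-1}(\ZZ)$ meets $\Lambda_\D$ and therefore contains it. Finally $\z(\Lambda_\D)$ is Zariski dense in $\ZZ$, since it carries a diffuse measure.
\end{proof}

\section{Extremal growth comes from subgroups}

Let $\mu$, $\D$, $A$ and $\ZZ$ be as in Theorem \ref{teo:rigid}. Our first aim is the following statement.

\begin{teo}\label{teo:interior}
The vector $\lambda(\mu)$ belongs to the relative interior of $\cone_\D$.
\end{teo}

We know that $\lambda(\mu)\in\cone_\D$. Fix a linear form $\varphi=(\varphi_\alpha)$ on $\R^\theta$ that is non-negative on $\cone_\D$ and vanishes at $\lambda(\mu)$. We must show that it vanishes on $\cone_\D$.

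\subsubsection*{Exchanging the ends of two geodesics}

For $x\neq y$ in $\partial\G$ put
$$\Gp(x,y)=\sum_\alpha\varphi_\alpha\log|\eta_\alpha(y)(\xi_\alpha(x))|.$$
Let $\mathscr K$ be the support of the law of $(\om^+,\om^-)$ on $A$. It is a compact set disjoint from the diagonal. The computation below is the one that expresses cross ratios in terms of Jordan projections; cf.\ Benoist \cite{benoist2}.

\begin{lema}\label{lema:monotone}
If $(x,y)$ and $(x',y')$ belong to $\mathscr K$, with $x\neq y'$ and $x'\neq y$, then
$$\Gp(x,y')+\Gp(x',y)\geq\Gp(x,y)+\Gp(x',y').$$
\end{lema}

\begin{proof}
The function $\varphi(F)$ has zero mean. By Atkinson's theorem \cite{atkinson}, for every set $A'$ of positive measure and every $\eps>0$, there are arbitrarily large $n$ and points $\om\in A'\cap\sigma^{-n}A'$ with $|\varphi(F_n(\om))|<\eps$. Apply this to the set of $\om\in A$ whose endpoints are $\eps$-close to $(x,y)$, and let $\eps\to0$. We obtain elements $g_k\in\D$ with $g_k\to x$ and $g_k^{-1}\to y$. By \eqref{eq:birkhoff} and (P2) they satisfy $\varphi(a(g_k))\to-\Gp(x,y)$. Choose $g_k'$ in the same way for $(x',y')$.

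By (P2), the spectral radius of $\tau_\alpha(g_kg_k')$, divided by $\|\tau_\alpha(g_k)\|\,\|\tau_\alpha(g_k')\|$, tends to $|\eta_\alpha(y)(\xi_\alpha(x'))|\,|\eta_\alpha(y')(\xi_\alpha(x))|$. Therefore
$$0\leq\varphi(\lambda(g_kg_k'))\to\Gp(x',y)+\Gp(x,y')-\Gp(x,y)-\Gp(x',y').\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:interior}]
Choose disjoint compact sets $U^+,U^-\subset\partial\G$ such that the law of $(\om^+,\om^-)$ on $A$ charges $U^+\times U^-$. Write its restriction to this product as $\int\nu_y\otimes\delta_y\,d\nu(y)$. By Theorem \ref{teo:rigid}, the measure $\nu$ and almost all the $\nu_y$ are concentrated on $\Lambda_\D$ and diffuse in $\ZZ$.

By Lusin's theorem there is a compact set $J\subset U^-\cap\Lambda_\D$ of positive $\nu$-measure on which $y\mapsto\nu_y$ is continuous. We may assume that, for all $y\in J$, the measure $\nu_y$ has the properties above and $\operatorname{supp}\nu_y\times\{y\}\subset\mathscr K$. Fix $y$ in the support of $\nu|_J$ and put $w=\z(y)$.

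Let $\mathbf H$ be the Zariski closure of $\rho(\D)$ and $\mathfrak h$ its Lie algebra. Since $\D$ acts minimally on $\Lambda_\D$, the orbit $\mathbf Hw$ is Zariski dense in $\ZZ$. An orbit of a complex algebraic group is smooth and open in its closure. Hence $\ZZ$ is a manifold near $w$, and the orbit map $\mathbf H\to\ZZ$ is a submersion at the identity.

Write points of $M$ as $z=(z_\alpha,z_\alpha^*)_\alpha$. For $X\in\mathfrak h$ consider the rational function
$$R_X(z,w')=\sum_\alpha\varphi_\alpha\frac{w'^*_\alpha(Xz_\alpha)}{w'^*_\alpha(z_\alpha)}.$$
Let $\mathfrak q$ be the space of those $X\in\mathfrak h$ for which $R_X(\cdot,w)$ is constant on its domain in $\ZZ$, and let $\mathfrak m$ be a complement of $\mathfrak q$ in $\mathfrak h$. For $y'\in J$ close to $y$ we can write
$$\z(y')=e^Xe^{X'}w,\qquad X=X(y')\in\mathfrak m,\quad X'=X'(y')\in\mathfrak q,$$
where $X$ and $X'$ tend to $0$ as $y'\to y$.

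Let $\mathscr N$ be a compact neighborhood of $\z(U^+)\cap\ZZ$ in $\ZZ$ on which no $w^*_\alpha(z_\alpha)$ vanishes. For $z\in\mathscr N$ and $w'=\z(y')$ put
$$f_{y'}(z)=\sum_\alpha\varphi_\alpha\log\left|\frac{w'^*_\alpha(z_\alpha)}{w^*_\alpha(z_\alpha)}\right|,\qquad\beta(g,z)=\sum_\alpha\varphi_\alpha\log\left|\frac{w^*_\alpha(gz_\alpha)}{w^*_\alpha(z_\alpha)}\right|.$$
Then $f_{y'}$ differs from $\beta(e^{-X'}e^{-X},\cdot)$ by a constant. The function $\beta$ is a cocycle, and $\frac d{dt}\beta(e^{tX},z)=R_X(e^{tX}z,w)$. In particular $\beta(e^{-X'},e^{-X}z)$ does not depend on $z\in\mathscr N$. Uniformly on $\mathscr N$ we obtain
\begin{equation}\label{eq:taylor}
f_{y'}(z)=C(y')-R_X(z,w)+O(\|X\|^2).
\end{equation}
On the other hand, Lemma \ref{lema:monotone} says that
\begin{equation}\label{eq:order}
f_{y'}(\z(x))\geq f_{y'}(\z(x'))\quad\text{for all }x\in\operatorname{supp}\nu_y,\ x'\in\operatorname{supp}\nu_{y'}.
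\end{equation}

We claim that $X(y')=0$ for all $y'\in J$ close enough to $y$. If not, take $y_k\to y$ in $J$ such that $X(y_k)/\|X(y_k)\|$ tends to a unit vector $X_\infty\in\mathfrak m$. Since $\nu_{y_k}\to\nu_y$, every point of $\operatorname{supp}\nu_y$ is a limit of points of $\operatorname{supp}\nu_{y_k}$. Divide \eqref{eq:order} by $\|X(y_k)\|$ and use \eqref{eq:taylor}. In the limit,
$$R_{X_\infty}(\z(x),w)\leq R_{X_\infty}(\z(x'),w)\quad\text{for all }x,x'\in\operatorname{supp}\nu_y.$$
So $R_{X_\infty}(\cdot,w)$ is constant on $\z(\operatorname{supp}\nu_y)$, and hence on $\ZZ$, because $\nu_y$ is diffuse. Thus $X_\infty\in\mathfrak q\cap\mathfrak m$, a contradiction.

By the claim and \eqref{eq:taylor}, the function $f_{y'}$ is constant on $\mathscr N$ for a set of $y'$ of positive $\nu$-measure. Differentiating at $\z(x)$, for $x\in\operatorname{supp}\nu_y$, gives
$$R_X(\z(x),\z(y'))=R_X(\z(x),w)\quad\text{for all }X\in\mathfrak h.$$
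Since $\nu$ is diffuse, the function $R_X(\z(x),\cdot)$ is constant on its domain in $\ZZ$.

Let $\g\in\D$ have infinite order, with fixed points $\g_\pm\in\Lambda_\D$. Choose $x\in\operatorname{supp}\nu_y$ different from both. Let $X$ be the logarithm of the hyperbolic part of $\rho(\g)$; it lies in $\mathfrak h$ because $\mathbf H$ is algebraic. The forms $\eta_\alpha(\g_-)$ and $\eta_\alpha(\g_+)$ are eigenvectors of the transpose of $X$, for its largest and smallest eigenvalues respectively. Hence
$$\varphi(\lambda(\g))=R_X(\z(x),\z(\g_-))=R_X(\z(x),\z(\g_+))=-\varphi(\lambda(\g^{-1})).$$
Both $\varphi(\lambda(\g))$ and $\varphi(\lambda(\g^{-1}))$ are non-negative, so they vanish.
\end{proof}

\subsubsection*{The growth indicator on a face}

\begin{teo}\label{teo:A}
Let $\rho$ be $\theta$-Anosov and assume $\psi_\G(v)>0$. There are non-elementary subgroups $\D_1,\ldots,\D_k$, vectors $v_j$ in the relative interior of $\cone_{\D_j}$, and $v_0\in\cone_\G$, such that
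$$v=v_0+v_1+\cdots+v_k\qquad\text{and}\qquad\psi_\G(v)\leq\sum_{j=1}^k\psi_{\D_j}(v_j).$$
Each $\cone_{\D_j}$ lies in the smallest face of $\cone_\G$ containing $v$. If $\rho$ is Zariski dense, the opposite inequality holds for any subgroups $\D_j$ and any decomposition of $v$ with $v_0\in\cone_\G$ and $v_j\in\cone_{\D_j}$.
\end{teo}

\begin{proof}
Take $\mu$ and $t$ as in Lemma \ref{lema:upper}. The point $(\lambda(\mu),h(\mu))$ is the average of the corresponding points for the ergodic components of $\mu$. In finite dimension, an average over a set is a finite convex combination of points of that set. So there are finitely many ergodic measures $\mu_j$ and numbers $t_j>0$ with
$$v=\sum t_j\lambda(\mu_j),\qquad\psi_\G(v)\leq\sum t_jh(\mu_j).$$
Let $v_0$ be the sum of the terms with zero entropy. It lies in $\cone_\G$, because $\G$ carries every ergodic measure. For the other terms, put $v_j=t_j\lambda(\mu_j)$ and let $\D_j$ be given by Theorem \ref{teo:rigid}. The first assertion follows from Theorem \ref{teo:interior} and Lemma \ref{lema:lower}.

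A face that contains $v$ contains $v_j$. It then contains $\cone_{\D_j}$, since $v_j$ is in the relative interior of this cone. The last assertion holds because $\psi_{\D_j}\leq\psi_\G$, and $\psi_\G$ is concave, homogeneous and non-negative on $\cone_\G$.
\end{proof}

This contains part iii) of Theorem A. The other two parts follow.

\begin{cor}\label{cor:faces}
The function $\psi_\G$ takes a positive value on a face if and only if the face contains $\cone_\D$ for some non-elementary $\D$. If $v$ spans an extreme ray and $\psi_\G(v)>0$, then $\cone_\D=\R_+v$ and $\psi_\D(v)=\psi_\G(v)$ for some non-elementary $\D$.
\end{cor}

\begin{proof}
The direct implication is in Theorem \ref{teo:A}. Conversely, a non-elementary subgroup $\D$ contains a non-abelian free group, so it grows exponentially with respect to $\|a\|$. By compactness of the sphere, $\psi_\D(v)>0$ for some unit vector $v$. Choose $\g_n\in\D$ such that the direction of $a(\g_n)$ tends to $v$, with $\g_n\to x$ and $\g_n^{-1}\to y$. Choose $g\in\D$ with $gx\neq y$. By \eqref{eq:jordan}, $\lambda(g\g_n)=a(\g_n)+O(1)$. Hence $v\in\cone_\D$.

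If $v$ spans an extreme ray, then in Theorem \ref{teo:A} one has $v_j=t_jv$ with $\sum t_j\leq1$. Thus $\psi_\G(v)\leq\max_j\psi_{\D_j}(v)\leq\psi_\G(v)$.
\end{proof}

\begin{cor}\label{cor:vanish}
Let $\rho$ be Zariski dense and $\theta$-Anosov.
\begin{itemize}
\item[i)] The extreme rays on which $\psi_\G$ is positive belong to a finite set that depends only on $G$ and $\theta$.
\item[ii)] The function $\psi_\G$ vanishes on every face with no non-zero $\ii$-invariant vector. In particular it vanishes on $\partial\cone_\G$ if $\theta=\{\alpha,\ii\alpha\}$ with $\alpha\neq\ii\alpha$.
\item[iii)] If every non-elementary subgroup has Zariski dense image, then $\psi_\G=0$ on $\partial\cone_\G$.
\end{itemize}
\end{cor}

\begin{proof}
Part iii) follows from Corollary \ref{cor:faces} and Theorem \ref{teo:BQ}.

For ii), the cone $\cone_\D$ contains the $\ii$-invariant vectors $\lambda(\g)+\lambda(\g^{-1})$, $\g\in\D$. When $\theta=\{\alpha,\ii\alpha\}$, the involution $\ii$ is a reflection of the plane $\mathfrak a_\theta$ that preserves $\cone_\G$, so it exchanges the two boundary rays.

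For i), let $\cone_\D=\R_+v$ with $\D$ non-elementary. After passing to a finite index subgroup, the Zariski closure $\mathbf H$ of $\rho(\D)$ is Zariski connected. Project $\rho(\D)$ to a reductive Levi factor $\mathbf H'$ of $\mathbf H$; this does not change Jordan projections in $G$. Let $\mathfrak b$ be a Cartan subspace of the semi-simple part of $\mathbf H'$. It is non-zero, because $\mathbf H$ contains a discrete non-abelian free group.

By the reductive version of Benoist's theorem \cite{limite,benoist2}, the limit cone of a Zariski dense subgroup of $\mathbf H'$ contains a non-empty open subset of $\mathfrak b$. Consider the map sending $X\in\mathfrak b$ to the Jordan projection of $e^X$ in $G$, projected to $\mathfrak a_\theta$. It sends this open set into $\R_+v$, and the Anosov condition shows that it is not zero there. It is piecewise linear with finitely many pieces, so $\R v$ is the image of one of these pieces. There are only finitely many conjugacy classes of semi-simple subalgebras in the Lie algebra of $G$ (Richardson \cite{richardson}), and i) follows.
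\end{proof}

\section{Hitchin representations}

Let $\tau_d:\PSL(2,\R)\to\PSL(d,\R)$ be the irreducible representation. A representation of the fundamental group $\G$ of a closed oriented surface of genus at least two is \emph{Hitchin} if it can be deformed to $\tau_d\circ j$, with $j$ discrete and faithful. It is then $\Pi$-Anosov (Labourie \cite{labourie}), and we take $\theta=\Pi$. Write $\alpha_k(v)=v_k-v_{k+1}$ for the simple roots and $\varpi_k(v)=v_1+\cdots+v_k$ for the fundamental weights. The \emph{simple root lengths} are the functions $\alpha_k\circ\lambda$.

\subsubsection*{Boundary values}

We use the following classification, which extends a theorem of Guichard.

\begin{teo}[Sambarino \cite{zariski}]\label{teo:closure}
Let $\rho$ be Hitchin and let $\D$ be non-elementary. Then $\rho(\D)$ is strongly irreducible. The Lie algebra of its Zariski closure is $\mathfrak{sl}(d,\R)$, a principal $\mathfrak{sl}(2,\R)$, $\mathfrak{sp}(d,\R)$ with $d$ even, $\mathfrak{so}(n,n+1)$ with $d=2n+1$, or the split $\mathfrak g_2$ with $d=7$.
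\end{teo}

If $\D$ is Fuchsian then $a(\g)=d_{\mathbb H^2}(o,\g o)\,u+O(1)$ on $\D$. So $\cone_\D=\R_+u$, and $\psi_\D(u)$ is the critical exponent of $\D$.

\begin{prop}\label{prop:hitchin}
If $\rho$ is Hitchin and Zariski dense, with $d\geq3$ and $d\neq7$, then $\psi_\G(v)=\delta(\rho)\max\{t\geq0:v-tu\in\cone_\G\}$ for every $v\in\partial\cone_\G$.
\end{prop}

\begin{proof}
The inequality $\geq$ follows from Theorem \ref{teo:BQ}. For the other one we may assume $\psi_\G(v)>0$. Let $\varphi\neq0$ be a linear form that is non-negative on $\cone_\G$ and vanishes at $v$. It vanishes on the cones $\cone_{\D_j}$ of Theorem \ref{teo:A}, so no $\rho(\D_j)$ is Zariski dense.

Suppose that the closure of some $\rho(\D_j)$ is symplectic or orthogonal. Then $\cone_{\D_j}$ spans the space of $\ii$-invariant vectors, so $\varphi\circ\ii=-\varphi$. Since $\cone_\G$ is $\ii$-invariant, $\varphi$ vanishes on $\cone_\G$, which is absurd. Hence every $\D_j$ is Fuchsian. Thus $v_j=t_ju$ and $\psi_\G(v)\leq\delta(\rho)\sum t_j$.
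\end{proof}

In the next statement $\G$ is any non-elementary hyperbolic group that admits the two length functions.

\begin{cor}\label{cor:stretch}
Let each of $\ell,\ell'$ be a simple root length of a Hitchin representation, or the translation length of a convex co-compact action on a real hyperbolic space. Assume that $L=\sup\ell'/\ell\neq1$. Then the exponential growth rate, with respect to $\ell$, of the conjugacy classes with $\ell'\geq(L-\eps)\ell$ tends to $0$ with $\eps$.
\end{cor}

\begin{proof}
The product of the two representations is Anosov, and the equation $\ell'=L\ell$ defines a face of its limit cone. Each conjugacy class of infinite order has a representative whose fixed points are uniformly far apart, and for these $a(\g)=\lambda(\g)+O(1)$ by \eqref{eq:jordan}. If the growth rate did not tend to zero then, by compactness, $\psi_\G$ would be positive at some point of the face. By Corollary \ref{cor:faces} we would have $\ell'=L\ell$ on a non-elementary subgroup $\D$.

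Pass to a finite index subgroup of $\D$. Then $\ell|_\D$ is a simple root of a simple adjoint group $\mathbf H$, evaluated on the Jordan projection of a Zariski dense representation $\D\to\mathbf H$. In the Hitchin case this follows from Theorem \ref{teo:closure}, since for each algebra in the list the $\alpha_k$ restrict to simple roots. In the hyperbolic case one restricts the action to the smallest invariant totally geodesic subspace. Define $\mathbf H'$ in the same way from $\ell'$.

By Theorem \ref{teo:BQ}, the image of $\D$ in $\mathbf H\times\mathbf H'$ is not Zariski dense. By Goursat's lemma its closure is the graph of an isomorphism. Applying Theorem \ref{teo:BQ} in $\mathbf H$, we find that one simple root of $\mathbf H$ is $L$ times another. This forces $L=1$.
\end{proof}

\subsubsection*{Positive growth on the boundary}

As in the quasi-Fuchsian examples of \cite{CK}, we keep a subgroup Fuchsian. The difficulty is to keep its direction on the boundary of the limit cone.

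\begin{prop}\label{prop:example}
Let $d\geq6$. In every genus there is a Zariski dense Hitchin representation that has a Fuchsian subgroup, and for which the form
$$\varphi=\varpi_1+\varpi_{d-1}-\tfrac{d-1}2(\alpha_3+\alpha_{d-3})$$
is non-negative on $\cone_\G$. Since $\varphi(u)=0$, it follows that $u\in\partial\cone_\G$ and $\psi_\G(u)>0$.
\end{prop}

\begin{proof}
We choose $t>1$ large, and then $R$ large. By the collar lemma there is a hyperbolic structure $j$ with a separating simple closed geodesic whose lifts are pairwise at distance at least $R$. This geodesic splits $\G$ as an amalgam of two free groups $\G_1,\G_2$ over a cyclic group, whose image we take to be diagonal. Write $\tau_d$ in a weight basis for which rotations act by orthogonal matrices. Put
$$b=t^{-2/d}\operatorname{diag}(t,1,\ldots,1,t).$$
Let $\rho$ be equal to $\tau_dj$ on $\G_1$ and to $b(\tau_dj)b^{-1}$ on $\G_2$. Letting $t$ decrease to $1$ shows that $\rho$ is Hitchin. The subgroup $\G_1$ is Fuchsian.

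The image of $\tau_d$ preserves a unique line of bilinear forms. These forms are anti-diagonal, so $b$ does not preserve this line. Every proper subalgebra in Theorem \ref{teo:closure} preserves a bilinear form. Hence $\rho$ is Zariski dense.

If $\g$ is conjugate into $\G_1$ or $\G_2$, then $\varphi(\lambda(\g))=0$. Otherwise its closed geodesic crosses the chosen one at angles $\vt_1,\ldots,\vt_n\in(0,\pi)$, with segments of lengths $r_i\geq R$ between the crossings. Let $k_\vt$ be the rotation of angle $\vt$ of the hyperbolic plane. The usual description of bending shows that $\rho(\g)$ is conjugate to
$$\prod_{i=1}^nB(\vt_i)^{\pm1}\exp(r_iu),\qquad\text{where }B(\vt)=\tau_d(k_\vt)\,b\,\tau_d(k_\vt)^{-1}.$$

Let $m_k(\vt)>0$ be the upper left $k\times k$ minor of $B(\vt)$. Write $\varphi=\sum c_k\varpi_k$ and put $f(\vt)=\sum c_k\log m_k(\vt)$. The anti-diagonal matrix $\tau_d(k_\pi)$ commutes with $b$, and hence with $B(\vt)$. By Jacobi's identity, the upper left $k\times k$ minor of $B(\vt)^{-1}$ is therefore $m_{d-k}(\vt)$. Since $c_k=c_{d-k}$, the matrix $B(\vt)^{-1}$ gives the same function $f$. Moreover $B(\pi-\vt)=B(-\vt)$ is conjugate to $B(\vt)$ by a diagonal matrix, so $f(\pi-\vt)=f(\vt)$.

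\emph{One crossing.} We claim that $f(\vt)\geq\sin^2\vt$ if $t$ is large. Assume $\vt\leq\pi/2$ and put $p=\sin^2\vt$. In this step the constants do not depend on $t$.

For $J\subset\{1,\ldots,d\}$ of cardinality $k$, let $\pi_J$ be the square of the minor of $\tau_d(k_\vt)$ with rows $1,\ldots,k$ and columns $J$. Then $\sum_J\pi_J=1$, and
$$\pi_J\asymp p^{\hgt J},\qquad\text{where }\hgt J=\sum_{i\in J}i-\frac{k(k+1)}2.$$
Indeed, write $k_\vt$ as a lower triangular matrix times an upper unipotent one. The minor is then $\cos^{k(d-k)}(\vt/2)\tan^{\hgt J}(\vt/2)$ times a constant, and this constant is a non-zero multiple of the Vandermonde determinant of $J$.

By the Cauchy-Binet formula, $m_k=t^{1-2k/d}E_k$ with
$$E_k=\sum_J\pi_J\,t^{\#(J\cap\{1,d\})-1}.$$
The powers of $t$ cancel in $f$, which gives
$$f=\log(E_1E_{d-1})+\frac{d-1}2\left(\log\frac{E_2E_4}{E_3^2}+\log\frac{E_{d-4}E_{d-2}}{E_{d-3}^2}\right).$$
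One has $E_1\asymp1$. For $k\geq2$, the least height of a set containing $1$ and $d$ is $d-k$, so $\log E_k=\log^+(tp^{d-k})+O(1)$. The function $k\mapsto\log^+(tp^{d-k})$ is convex. Hence $f\geq\log^+(tp)-C$, and there is a constant $C_0$ such that $f\geq1\geq p$ whenever $tp\geq C_0$.

Assume now $tp\leq C_0$, with $t$ large. For every $k$ one has $E_k\geq\pi_{\{1,\ldots,k\}}\geq1-Cp$. Both $E_3$ and $E_{d-3}$ are at most $1+Ctp^3\leq1+Cp$. Every set of cardinality $d-1$ meets $\{1,d\}$, so $E_{d-1}\geq1+c(t-1)p$. As $tp$ is bounded, we obtain $f\geq c(t-1)p-Cp\geq p$. This proves the claim, and we fix such a $t$.

\emph{Several crossings.} From now on the constants may depend on $t$, but not on $R$. In $\wedge^k\R^d$ put $e=e_1\wedge\cdots\wedge e_k$. The matrix $\exp(ru)$ multiplies $e$ by $\exp(r\varpi_k(u))$, and its norm on $e^\perp$ is smaller by the factor $\exp(-r)$. In the decomposition $\R e\oplus e^\perp$, the matrix $\wedge^kB(\vt)^{\pm1}$ is bounded and its first entry is bounded below. Its off-diagonal blocks are $O(\sin\vt)$, because $B(0)=B(\pi)=b$.

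Consider the affine chart $w\mapsto\R(e+w)$, $w\in e^\perp$. For $R$ large, every factor $B(\vt_i)^{\pm1}\exp(r_iu)$ maps a fixed large ball into itself as a contraction. The attracting line of the product therefore gives a cyclic sequence $(w_i)$ in this ball, such that the $i$-th factor sends $w_{i+1}$ to $w_i$. One has
$$\|w_i\|\leq C\sin\vt_i+C\exp(-R)\|w_{i+1}\|,$$
and so $\sum\|w_i\|^2\leq C\sum\sin^2\vt_i$. With $k_i=k$ or $d-k$ according to the sign of the $i$-th exponent,
$$\varpi_k(\lambda(\g))=\sum_i\Big(r_i\varpi_k(u)+\log m_{k_i}(\vt_i)+O\big(\exp(-R)\,\|w_{i+1}\|\sin\vt_i\big)\Big).$$
Since $\varphi(u)=0$, the claim and the Cauchy-Schwarz inequality give
$$\varphi(\lambda(\g))\geq\big(1-C\exp(-R)\big)\sum_i\sin^2\vt_i,$$
which is positive for $R$ large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{atkinson} G.~Atkinson. Recurrence of co-cycles and random walks. {\em J. London Math. Soc.}, 13, 1976.

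\bibitem{BaPS} L.~Barreira, Y.~Pesin and J.~Schmeling. Dimension and product structure of hyperbolic measures. {\em Ann. of Math.}, 149, 1999.

\bibitem{limite} Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires. {\em Geom. Funct. Anal.}, 7, 1997.

\bibitem{benoist2} Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires II. {\em Adv. Stud. Pure Math.}, 26, 2000.

\bibitem{BPS} J.~Bochi, R.~Potrie and A.~Sambarino. Anosov representations and dominated splittings. {\em J. Eur. Math. Soc.}, 21, 2019.

\bibitem{BR} J.~Bochi and M.~Rams. The entropy of Lyapunov-optimizing measures of some matrix cocycles. {\em J. Mod. Dyn.}, 10, 2016.

\bibitem{BS} E.~Breuillard and C.~Sert. The joint spectrum. {\em J. London Math. Soc.}, 103, 2021.

\bibitem{burger} M.~Burger. Kazhdan constants for $\SL(3,\mathbb Z)$. {\em J. Reine Angew. Math.}, 413, 1991.

\bibitem{CK} R.~Canary and D.~M. Kim. Extremal entropy for products of Fuchsian representations. arXiv:2609.10325, 2026.

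\bibitem{CDPW} L.~Carvajales, X.~Dai, R.~Potrie and A.~Wienhard. Thurston's asymmetric metrics for Anosov representations. arXiv preprint, 2022.

\bibitem{epstein} D.~Epstein, J.~Cannon, D.~Holt, S.~Levy, M.~Paterson and W.~Thurston. {\em Word processing in groups}. Jones and Bartlett, 1992.

\bibitem{furstenberg} H.~Furstenberg. Noncommuting random products. {\em Trans. Amer. Math. Soc.}, 108, 1963.

\bibitem{GS} R.~Gao and W.~Shen. Low complexity of optimizing measures over an expanding circle map. arXiv:2206.05467, 2022.

\bibitem{GGKW} F.~Gu\'eritaud, O.~Guichard, F.~Kassel and A.~Wienhard. Anosov representations and proper actions. {\em Geom. Topol.}, 21, 2017.

\bibitem{GK} F.~Gu\'eritaud and F.~Kassel. Maximally stretched laminations on geometrically finite hyperbolic manifolds. {\em Geom. Topol.}, 21, 2017.

\bibitem{GW} O.~Guichard and A.~Wienhard. Anosov representations: domains of discontinuity and applications. {\em Invent. Math.}, 190, 2012.

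\bibitem{IS} A.~Ioana and Y.~Shalom. Rigidity for equivalence relations on homogeneous spaces. {\em Groups Geom. Dyn.}, 7, 2013.

\bibitem{KLP} M.~Kapovich, B.~Leeb and J.~Porti. A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings. {\em Geom. Topol.}, 22, 2018.

\bibitem{KOW} D.~M. Kim, H.~Oh and Y.~Wang. Properly discontinuous actions, growth indicators, and conformal measures for transverse subgroups. {\em Math. Ann.}, 2025.

\bibitem{labourie} F.~Labourie. Anosov flows, surface groups and curves in projective space. {\em Invent. Math.}, 165, 2006.

\bibitem{LRW} D.~D. Long, A.~W. Reid and M.~Wolff. Most Hitchin representations are strongly dense. arXiv:2202.09306, 2022.

\bibitem{PS} R.~Potrie and A.~Sambarino. Eigenvalues and entropy of a Hitchin representation. {\em Invent. Math.}, 209, 2017.

\bibitem{quint2} J.-F. Quint. Divergence exponentielle des sous-groupes discrets en rang sup\'erieur. {\em Comment. Math. Helv.}, 77, 2002.

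\bibitem{quints} J.-F. Quint. L'indicateur de croissance des groupes de Schottky. {\em Ergod. Th. \& Dynam. Sys.}, 23, 2003.

\bibitem{richardson} R.~W. Richardson. A rigidity theorem for subalgebras of Lie and associative algebras. {\em Illinois J. Math.}, 11, 1967.

\bibitem{hyper} A.~Sambarino. Hyperconvex representations and exponential growth. {\em Ergod. Th. \& Dynam. Sys.}, 34, 2014.

\bibitem{zariski} A.~Sambarino. Infinitesimal Zariski closures of positive representations. arXiv:2012.10276, 2020.

\bibitem{thurston} W.~Thurston. Minimal stretch maps between hyperbolic surfaces. arXiv:math/9801039, 1998.

\bibitem{tits} J.~Tits. Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps quelconque. {\em J. Reine Angew. Math.}, 247, 1971.

\bibitem{walters} P.~Walters. {\em An introduction to ergodic theory}. Springer, 1982.

\end{thebibliography}

\end{document}
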